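\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\calclayout

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\dx}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\fra}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\epsilon}{\varepsilon}
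\renewcommand{\L}{\operatorname{L}}
\renewcommand{\H}{\operatorname{H}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\allowdisplaybreaks
\title[Nash's $G$ bound across the diffusion limit]{Nash's $G$ bound for the kinetic Fokker--Planck equation across the diffusion limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a $G$ bound for the kinetic Fokker--Planck equation with friction, a bounded Lipschitz potential and a measurable diffusion matrix, with a constant that does not deteriorate at large times. It gives two-sided Gaussian bounds on the fundamental solution for all times $t\ge1$, as well as a weak Harnack inequality and a H\"older estimate that are uniform in the Knudsen number. The full Harnack inequality turns out not to be uniform. As an application, we prove a quenched local limit theorem for Langevin dynamics in a stationary ergodic medium.
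\end{abstract}
\maketitle

\section{Introduction}

This article studies the large-scale behaviour of the kinetic Fokker--Planck equation
\begin{equation}\label{eq:kfp}
(\partial_t+v\cdot\nabla_x-\nabla U\cdot\nabla_v)f+\nabla_v^*(\fra\nabla_vf)=0,
\qquad \nabla_v^*F:=-\nabla_v\cdot F+v\cdot F .
\end{equation}
The unknown $f=f(t,x,v)$, with $x,v\in\R^d$, is the density of particles relative to the Gibbs measure
\[
\mathrm d\mu=\ee^{-U(x)}\dx x\dx\gamma(v),\qquad \mathrm d\gamma=(2\pi)^{-d/2}\ee^{-\abs v^2/2}\dx v .
\]
A weak solution in an open set is a distributional solution with $f,\nabla_vf\in\L^2_\loc$. The matrix $\fra=\fra(t,x,v)$ is symmetric and measurable, the potential $U=U(x)$ is Lipschitz, and almost everywhere
\begin{gather}
0<\lambda\,\id\le\fra\le\Lambda\,\id, \tag{\textbf{H1}}\label{H1}\\
\abs U+\abs{\nabla U}\le L. \tag{\textbf{H2}}\label{H2}
\end{gather}
A constant is called \emph{universal} if it depends only on $d,\lambda,\Lambda,L$. The letters $c$ and $C$ denote positive universal constants.

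For parabolic equations with measurable coefficients, Nash \cite{Nash} derived H\"older continuity from a lower bound on a weighted mean of the logarithm of the fundamental solution, the $G$ bound. Moser \cite{Moser} proved the Harnack inequality and Aronson \cite{Aronson} proved two-sided Gaussian bounds. Fabes and Stroock \cite{FS} later recovered both from the $G$ bound.

The same results are now available for the Kolmogorov equation, which is \eqref{eq:kfp} without friction and potential. H\"older continuity and the Harnack inequality are proved in \cite{WZ,GIMV,GM,DMNZ}, and the fundamental solution is constructed and estimated in \cite{LPP,AIN2}; see \cite{Auscher} for lower order terms. Dietert and Niebel \cite{DN} obtained the $G$ bound for this equation and deduced the lower bound from it.

Equation \eqref{eq:kfp} connects these two theories. At times and distances below one it is a perturbation of the Kolmogorov equation. At large scales it is observed in the variables $(\epsilon^2t,\epsilon x,v)$, where $\epsilon$ is the Knudsen number, and it takes the form
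\begin{equation}\label{eq:knudsen}
\epsilon^2\partial_tf+\epsilon v\cdot\nabla_xf-(\nabla U)(x/\epsilon)\cdot\nabla_vf+\nabla_v^*(\fra\nabla_vf)=0 .
\end{equation}
For $U=0$ and $\fra=\fra(t,x)$, the classical diffusion limit of \eqref{eq:knudsen} is $\partial_tu=\nabla\cdot(\fra^{-1}\nabla u)$, that is, Nash's equation. It is natural to ask whether the kinetic estimates survive this limit. The known proofs do not decide this. They rest on the kinetic dilations, which friction destroys, and chaining the local Harnack inequality produces a constant of size $\exp(C\epsilon^{-2})$.

Some large-scale information is known. Decay of $\L^2$ norms at the rate of the heat equation was obtained by hypocoercivity in \cite{BDMMS}, and space-time Poincar\'e inequalities were developed in \cite{AAMN,CLW,DHHM}. Gaddy proved a large-time upper bound of Nash--Aronson type \cite{Gaddy1} and a large-scale regularity theory for periodic coefficients \cite{Gaddy2}. We know of no lower bound, and no H\"older estimate uniform in $\epsilon$, for general coefficients.

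\bigskip

We prove these estimates under \eqref{H1} and \eqref{H2} alone. Let $\Gamma(t,x,v,s,y,w)$ be the fundamental solution of \eqref{eq:kfp} with respect to $\mu$, see Section~\ref{sec:local}. For $\tau\ge1$, let $\varphi_\tau(x)$ be the multiple of $\exp(-(\abs{x_1}+\dots+\abs{x_d})/\sqrt\tau)$ with $\int\varphi_\tau\dx\mu=1$. The central estimate is a $G$ bound in the diffusive scaling.

\begin{lemma}\label{lem:G}
For all $\tau\ge1$ and $\abs y,\abs w\le\sqrt\tau$,
\[
\int_{\R^{2d}}\log\big(\tau^{d/2}\,\Gamma(\tau,x,v,0,y,w)\big)\,\varphi_\tau(x)\dx\mu(x,v)\ge-C .
\]
\end{lemma}

It supplies the lower half of our main result.

\begin{theorem}\label{thm:bounds}
For all $x,y,v,w\in\R^d$ and $\tau=t-s\ge1$,
\begin{align}
\Gamma(t,x,v,s,y,w)&\le\frac C{\tau^{d/2}}\exp\Big(-c\,\frac{\abs{x-y}^2}\tau+C\,\frac{\abs v^2+\abs w^2}\tau\Big),\label{eq:upper}\\
\Gamma(t,x,v,s,y,w)&\ge\frac c{\tau^{d/2}}\exp\Big(-C\,\frac{\abs{x-y}^2}\tau-C\,\frac{\abs v^2+\abs w^2}\tau\Big).\label{eq:lower}
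\end{align}
\end{theorem}

Thus Aronson's bounds hold in their parabolic form as long as $\abs v,\abs w\le\sqrt\tau$. The velocity terms cannot be dropped: for $\fra=\id$, $U=0$ and large $\tau$, the explicit kernel behaves like $\tau^{-d/2}\exp(-\abs{x-y-v-w}^2/4\tau)$.

The next theorem concerns local solutions. The cylinders adapted to large scales are $\Q_r=(-r^2,0)\times B_r\times B_r$.

\begin{theorem}\label{thm:holder}
There are universal $K\ge2$ and $\beta\in(0,1)$ with the following properties.
\begin{enumerate}[(a)]
\item If $r\ge1$ and $f\ge0$ is a weak solution of \eqref{eq:kfp} in $\Q_{Kr}$, then
\[
r^{-d}\int_{B_r\times B_r}f(-2r^2,\cdot)\dx\mu\le C\inf_{\Q_r}f .
\]
\item If $1\le r\le R$ and $f$ is a bounded weak solution of \eqref{eq:kfp} in $\Q_R$, then
\[
\osc_{\Q_r}f\le C(r/R)^\beta\osc_{\Q_R}f .
\]
\item If $0<\epsilon\le1$ and $f$ is a bounded weak solution of \eqref{eq:knudsen} in $(-1,0)\times B_1\times\R^d$, then on $(-\frac12,0)\times B_{1/2}\times B_1$
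\[
\abs{f(t,x,v)-f(t',x',v')}\le C\big(\abs{t-t'}^{1/2}+\abs{x-x'}+\epsilon\abs{v-v'}\big)^\beta\norm f_\infty .
\]
\end{enumerate}
\end{theorem}

No regularity of $\fra$ enters. Part (c) therefore also covers nonlinear models such as those of \cite{IM,AZ}, where $\fra$ is a power of $\int f\dx\gamma$, whenever $f$ lies between two positive constants.

Both the parabolic and the Kolmogorov equation satisfy the full Harnack inequality. Between the two regimes it breaks down, and the exponent one in (a) is optimal.

\begin{prop}\label{prop:fail}
Let $\fra=\id$, $U=0$, $K\ge1$ and $p>1$. There are a universal $M$ and smooth solutions $f_r\ge0$ of \eqref{eq:kfp} in $\R\times B_{Kr}\times\R^d$ such that
\[
\Big(r^{-d}\int_{B_r\times B_M}f_r(-2r^2,\cdot)^p\dx\mu\Big)^{1/p}\Big/\sup_{\Q_r}f_r\longrightarrow\infty\qquad\text{as }r\to\infty .
\]
\end{prop}

The obstruction is a beam of fast particles that enters from outside and is stopped by friction in a small region. This resembles the failure of the Harnack inequality for nonlocal kinetic equations \cite{KW}, although our equation is local.

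Finally we turn to random media. Let $(\theta_x)_{x\in\R^d}$ be a measurable, measure-preserving and ergodic action on a probability space $(\Omega,\mathbb P)$. Let $\fra=\fra(\theta_x\omega,v)$ and $U=U(\theta_x\omega)$ satisfy \eqref{H1} and \eqref{H2} with deterministic constants, and put $\bar\rho=\E\,\ee^{-U}$.

\begin{theorem}\label{thm:llt}
There is a deterministic positive definite matrix $\Sigma$ such that, almost surely, for every $M\ge1$,
\[
\lim_{t\to\infty}\ \sup\ \abs{t^{d/2}\,\Gamma(t,x,v,0,y,w)-\frac{\exp\big(-\Sigma^{-1}(x-y)\cdot(x-y)/4t\big)}{\bar\rho\,\sqrt{\det(4\pi\Sigma)}}}=0,
\]
where the supremum is over $x\in\R^d$, $\abs y\le M\sqrt t$ and $\abs v,\abs w\le M$.
\end{theorem}

The central limit theorem for Langevin dynamics in a random potential is due to Papanicolaou and Varadhan \cite{PV}. See \cite{Benabou} for unbounded potentials and \cite{HP} for the periodic case. The results of \cite{PV,Benabou} involve an average over the medium. To our knowledge, Theorem~\ref{thm:llt} and the invariance principle in Corollary~\ref{cor:ip} are the first that hold in almost every realisation of a general ergodic medium. We obtain no rate of convergence, and we do not treat unbounded potentials.

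\medskip

The argument is organised as follows. Section~\ref{sec:local} collects the local theory. In Section~\ref{sec:upper} we prove \eqref{eq:upper} with the weights of Davies \cite{Davies} and an iteration in the manner of \cite{FS}. The iteration stops at the exponent $q\approx\tau$, which produces the factor $\exp(C\abs v^2/\tau)$.

Lemma~\ref{lem:G} is proved in Section~\ref{sec:G}. In place of the trajectories of \cite{DN}, we use a first moment in $v$ of the equation for $\log\Gamma$. This gives a Poincar\'e inequality with an additional term that is quadratic in the gradient. Because of that term, the resulting inequality for $G$ is too weak to give a universal bound by itself. It does improve the crude bound $G\ge-C\tau$, which follows from the local theory, to $G\ge-C$. Sections~\ref{sec:lower}--\ref{sec:random} draw the consequences.

\section{Local estimates and the fundamental solution}\label{sec:local}

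We write $\T=v\cdot\nabla_x-\nabla U\cdot\nabla_v$, which is skew-symmetric in $\L^2(\mu)$. The norm of $\L^p(\mu)$ is $\norm\cdot_p$, and $\bar f=\int f\dx\gamma$. Besides the Gaussian Poincar\'e inequality
\begin{equation}\label{eq:gp}
\int\abs{f-\bar f}^2\dx\gamma\le\int\abs{\nabla_vf}^2\dx\gamma,
\end{equation}
we use two consequences of integration by parts:
\begin{equation}\label{eq:gibp}
\int vf\dx\gamma=\int\nabla_vf\dx\gamma,\qquad
\int\abs v^2f^2\dx\gamma\le2d\int f^2\dx\gamma+4\int\abs{\nabla_vf}^2\dx\gamma .
\end{equation}
The hypotheses are invariant under translations in $(t,x)$. The substitution $(t,v)\mapsto(-t,-v)$ preserves $\mu$ and turns the adjoint equation into one of the form \eqref{eq:kfp}. Hence every statement below has an \emph{adjoint version} with the same constants.

Let $\V=\{f\in\L^2(\mu):\nabla_vf\in\L^2(\mu)\}$. For a bounded interval $I$, let $\W$ be the space of $f\in\L^2(I;\V)$ with $(\partial_t+\T)f\in\L^2(I;\V')$. Functions in $\mathrm C_c^\infty(\bar I\times\R^{2d})$ are dense in $\W$. Indeed, $\nabla U\cdot\nabla_v$ maps $\V$ to $\L^2(\mu)$, and cutting off first in $v$ and then in $x$ reduces the claim to the density results of \cite{AAMN,AIN1}. Consequently $\W\subset\mathrm C(\bar I;\L^2(\mu))$, and the product and chain rules for $\partial_t+\T$ hold in $\W$. Lions' theorem \cite{Lions} gives, for $h\in\L^2(\mu)$, a solution $f(t)=P_{t,s}h$ in $\W$ with $f(s)=h$. It is unique because of the energy identity
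\[
\frac12\frac{\mathrm d}{\mathrm dt}\norm f_2^2=-\int\fra\nabla_vf\cdot\nabla_vf\dx\mu .
\]

\begin{lemma}\label{lem:weights}
Let $f=P_{\cdot,s}h$.
\begin{enumerate}[(a)]
\item If $\psi=\psi(x)$ is $\alpha$-Lipschitz, then
\[
\norm{\ee^\psi f(t)}_2^2+\lambda\int_s^t\norm{\ee^\psi\nabla_vf}_2^2\dx t'\le\ee^{4\alpha^2(t-s)/\lambda}\norm{\ee^\psi h}_2^2 .
\]
\item There is a universal $\vartheta_0>0$ such that, if $\vartheta\colon[s,t]\to[0,\vartheta_0]$ satisfies $\abs{\vartheta'}\le\vartheta_0$, then
\[
\norm{\ee^{\vartheta(t)\abs v^2}f(t)}_2\le\ee^{C(t-s)}\norm{\ee^{\vartheta(s)\abs v^2}h}_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a bounded Lipschitz function $\phi$, the function $g=\ee^\phi f$ satisfies
\[
\frac12\frac{\mathrm d}{\mathrm dt}\norm g_2^2+\lambda\norm{\nabla_vg}_2^2\le\int\big(\Lambda\abs{\nabla_v\phi}^2+\partial_t\phi+\T\phi\big)g^2\dx\mu .
\]
For (a), take for $\phi$ a truncation of $\psi$. By \eqref{eq:gibp}, the right-hand side equals
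\begin{equation}\label{eq:davies}
2\int g\,\nabla\phi\cdot\nabla_vg\dx\mu\le\frac\lambda2\norm{\nabla_vg}_2^2+\frac{2\alpha^2}\lambda\norm g_2^2 .
\end{equation}
For (b), take $\phi=\vartheta(t)\min(\abs v^2,n)$ and $\vartheta_0\le1$. The right-hand side is at most $C\vartheta_0\int(1+\abs v^2)g^2\dx\mu$. By \eqref{eq:gibp} this is at most $\lambda\norm{\nabla_vg}_2^2+C\norm g_2^2$ for small $\vartheta_0$. In both cases we apply Gronwall's lemma and remove the truncation.
\end{proof}

We import three results of Golse, Imbert, Mouhot and Vasseur \cite{GIMV}, see also \cite{GM}. Let $f$ be a weak solution of
\[
(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot(\fra\nabla_vf)+B\cdot\nabla_vf\quad\text{in }(-1,0]\times B_1\times B_1,
\]
where $\fra$ satisfies \eqref{H1} and $B$ is universally bounded. Then:
\begin{itemize}
\item $f$ satisfies interior H\"older estimates with a universal exponent;
\item $f_+(0)\le C\norm{f_+}_{\L^2}$;
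\item if $f\ge0$, then $f(-\Delta,x,v)\le Cf(0)$ for $\abs x,\abs v\le\epsilon_0$, with universal $\Delta,\epsilon_0\in(0,1)$.
\end{itemize}

\begin{lemma}\label{lem:local}
Weak solutions of \eqref{eq:kfp} are locally H\"older continuous and satisfy the following.
\begin{enumerate}[(a)]
\item If $f$ is a solution in $\mathcal Z=(t-\frac14,t]\times B_1(x)\times B_1(v)$, then
\[
f_+(t,x,v)\le C\ee^{\abs v^2/2}\norm{f_+}_{\L^2(\mathcal Z,\,\mathrm dt\,\mathrm d\mu)} .
\]
\item Let $\frac12\le t-t'\le T$ and $M\ge1+\abs{x-x'}+\abs v+\abs{v'}$. If $f\ge0$ is a solution in $(t'-\frac14,t]\times B_{C_TM}(x)\times B_{C_TM}$, then
\[
f(t',x',v')\le\ee^{C_TM^2}f(t,x,v).
\]
Here $C_T$ depends only on $T$ and universal constants.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation \eqref{eq:kfp} has the above form with $B=\nabla U-\fra v$. For $\rho\le1/(2+2\abs v)$, the change of variables
\[
(\tilde t,\tilde x,\tilde v)\mapsto(t+\rho^2\tilde t,\ x+\rho^3\tilde x+\rho^2\tilde tv,\ v+\rho\tilde v)
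\]
maps the unit cylinder into $\mathcal Z$ and makes the drift universally bounded. Take $\rho=1/(2+2\abs v)$. Then $\rho^{-4d-2}\le C\ee^{\abs v^2/2}$, and the density of $\mu$ on the image is at least $c\,\ee^{-\abs v^2/2}$. This gives (a).

For (b), let $X$ be the cubic polynomial with $(X,\dot X)=(x',v')$ at time $t'$ and $(X,\dot X)=(x,v)$ at time $t$. On $[t',t]$ we have $\abs{X-x}+\abs{\dot X}+\abs{\ddot X}\le C_TM$. Divide this interval into steps of length $\Delta\rho^2$, with $\rho$ comparable to $c_T/M$. In one step, the velocity changes by at most $C_TM\rho^2$, and the position deviates from free transport by at most $C_TM\rho^4$. For small $c_T$, these quantities are below $\epsilon_0\rho$ and $\epsilon_0\rho^3$. So the Harnack inequality applies to each of the $O(M^2)$ steps.
\end{proof}

Testing with the negative part shows that $P_{t,s}$ preserves positivity. For compactly supported $h$, Lemma~\ref{lem:weights}(a) gives exponential decay in $x$, so we may test with $1$, and $\int P_{t,s}h\dx\mu=\int h\dx\mu$. By Lemmas~\ref{lem:weights}(a) and~\ref{lem:local}(a), with a smaller $\rho$ if $t-s$ is small, $h\mapsto P_{t,s}h(x,v)$ is a bounded functional on $\L^2(\ee^{-2\abs y}\mu)$, locally uniformly in $(t,x,v)$. The same holds for the adjoint. Splitting at an intermediate time, we obtain a kernel $\Gamma\ge0$, continuous on $\{s<t\}$, with
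\[
P_{t,s}h(x,v)=\int\Gamma(t,x,v,s,y,w)h(y,w)\dx\mu(y,w).
\]
It solves \eqref{eq:kfp} in $(t,x,v)$ and the adjoint equation in $(s,y,w)$. It satisfies the Chapman--Kolmogorov identity and has unit $\mu$-mass in $(x,v)$ as well as in $(y,w)$. In particular, Jensen's inequality applies to $P_{t,s}$, which is a contraction on every $\L^p(\mu)$.

The last tool is a Poincar\'e inequality at unit scale. We include the short proof, which is that of \cite{AAMN,CLW}.

\begin{lemma}\label{lem:poincare}
Let $I$ be an interval of length one and $B\subset\R^d$ a cube of side $4$. If $(\partial_t+\T)f=\nabla_v^*F+S$ in $I\times B\times\R^d$, and $f,\nabla_vf,F,S$ belong to $\L^2(\mathrm dt\,\mathrm d\mu)$ on this set, then in the norm of that space
\[
\inf_{m\in\R}\norm{f-m}\le C\big(\norm{\nabla_vf}+\norm F+\norm S\big).
\]
\end{lemma}

\begin{proof}
Put $f^\perp=f-\bar f$ and $S'=S+\nabla U\cdot\nabla_vf$. Integrating the equation against $\mathrm d\gamma$ and $v_i\dx\gamma$ gives
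\begin{align*}
\partial_t\bar f&=-\nabla_x\cdot\int vf^\perp\dx\gamma+\int S'\dx\gamma,\\
\partial_{x_i}\bar f&=-\partial_t\int v_if^\perp\dx\gamma-\nabla_x\cdot\int v\,v_if^\perp\dx\gamma+\int(F_i+v_iS')\dx\gamma .
\end{align*}
By \eqref{eq:gp}, the norm of $\nabla_{t,x}\bar f$ in $\H^{-1}(I\times B)$ is bounded by the right-hand side of the claim. Ne\v cas' inequality \cite{Necas} states that $\inf_m\norm{\bar f-m}_{\L^2}\le C\norm{\nabla_{t,x}\bar f}_{\H^{-1}}$ on $I\times B$. Another application of \eqref{eq:gp} concludes the proof.
\end{proof}

\section{The upper bound on the fundamental solution}\label{sec:upper}

From now on, $\tau=t-s$. We begin with a small gain of integrability at the parabolic rate.

\begin{lemma}\label{lem:decay}
With $p=2+4\vartheta_0$, we have $\norm{P_{t,s}h}_p\le C\tau^{-\frac d2(\frac12-\frac1p)}\norm h_2$ for $\tau\ge1$.
\end{lemma}

\begin{proof}
Let $\norm h_2=1$ and $u=P_{s+1,s}h$. Lemma~\ref{lem:local}(a) gives $\abs u\le C\ee^{\abs v^2/2}$. Lemma~\ref{lem:weights}(b) with $\vartheta(t')=\vartheta_0(t'-s)$ gives $\norm{\ee^{\vartheta_0\abs v^2}u}_2\le C$. Hence
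\[
\int\abs u^p\dx\mu\le C\int u^2\ee^{2\vartheta_0\abs v^2}\dx\mu\le C .
\]
By the adjoint version and duality, $P_{s+1,s}$ is also bounded from $\L^{p'}$ to $\L^2$.

Now let $\norm h_{p'}=1$, $f=P_{\cdot,s}h$ and $E_n=\norm{f(s+n)}_2^2$, so that $E_1\le C$. Fix $n\ge1$ and $I=(s+n,s+n+1)$. For $k\in\Z^d$, let $m_k$ be the mean of $\bar f$ over $I\times(k+[0,1)^d)$. Then $\norm m_{\ell^{p'}}\le C$. Apply Lemma~\ref{lem:poincare} on $k+(-2,2)^d$, sum over $k$, and use the energy identity. This gives
\[
\int_I\norm f_2^2\dx t'\le C\sum_km_k^2+C(E_n-E_{n+1}),\qquad
\sum_{\abs{k-l}=1}\abs{m_k-m_l}^2\le C(E_n-E_{n+1}).
\]
Partition $\Z^d$ into cubes of side $N\ge1$. On each cube we use the discrete Poincar\'e inequality, and we bound the mean by H\"older's inequality. Since $p'\le2$, we obtain with $\nu=d(1-2/p)$
\[
\sum_km_k^2\le CN^2\sum_{\abs{k-l}=1}\abs{m_k-m_l}^2+N^{-\nu}\norm m_{\ell^{p'}}^2 .
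\]
Therefore
\[
E_{n+1}\le C_0N^2(E_n-E_{n+1})+C_0N^{-\nu}\qquad\text{for all integers }n,N\ge1,
\]
where we may assume $E_1\le2C_0$. As long as $E_{n+1}>2C_0N^{-\nu}$, we have $E_n\ge(1+cN^{-2})E_{n+1}$. So it takes at most $CN^2$ steps to pass from the level $2C_0(N/2)^{-\nu}$ to the level $2C_0N^{-\nu}$. Summing over dyadic $N$ yields $E_n\le Cn^{-\nu/2}$. This is the asserted bound from $\L^{p'}$ to $\L^2$, and duality with the adjoint version finishes the proof.
\end{proof}

\begin{prop}\label{prop:L2}
If $\tau\ge\frac12$ and $\psi$ is $\alpha$-Lipschitz, then
\[
\norm{\ee^{\psi-\psi(x)}\,\Gamma(t,x,v,s,\cdot)}_2\le C\tau^{-d/4}\exp\big(C\alpha^2\tau+C\abs v^2/\tau\big).
\]
\end{prop}

\begin{proof}
We may assume that $\psi$ is bounded. By duality, and after changing the sign of $\psi$, it suffices to show for $h\ge0$ and $f=P_{\cdot,s}h$ that
\begin{equation}\label{eq:2infty}
\ee^{\psi(x)}f(t,x,v)\le C\tau^{-d/4}\exp\big(C\alpha^2\tau+C\abs v^2/\tau\big)\norm{\ee^\psi h}_2 .
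\end{equation}
If $\tau$ is below a universal constant, this follows from Lemmas~\ref{lem:weights}(a) and~\ref{lem:local}(a), since $\alpha\le1+\alpha^2$. So let $\tau$ be large.

Let $P$ be the evolution operator over any interval of length $\sigma\ge1$, and let $u\ge0$. By the Cauchy--Schwarz inequality for the kernel,
\[
\ee^\psi Pu\le\big(\ee^{2\psi}P(\ee^{-\psi}u)\big)^{1/2}\big(P(\ee^\psi u)\big)^{1/2}.
\]
Define $\kappa>1$ by $\frac1{2\kappa}=\frac14+\frac1{2p}$. H\"older's inequality, Lemma~\ref{lem:weights}(a) and Lemma~\ref{lem:decay} give the case $q=2$ of
\begin{equation}\label{eq:step}
\norm{\ee^\psi Pu}_{\kappa q}\le C^{1/q}\,\sigma^{-\frac d2(\frac1q-\frac1{\kappa q})}\,\ee^{Cq\alpha^2\sigma}\norm{\ee^\psi u}_q,\qquad q\ge2 .
\end{equation}
The general case follows by applying this case to $u^{q/2}$ and $q\psi/2$, because $(Pu)^{q/2}\le P(u^{q/2})$.

Set $q_k=2\kappa^k$, and let $n$ be the first index with $q:=q_n\ge\tau$. For $0\le k<n$, put
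\[
\sigma_k=\max\{1,c_0\tau\kappa^{-2k}\},\qquad c_0=(1-\kappa^{-2})/4 .
\]
Since $n\le C\log\tau$ and $\tau$ is large, $\sum\sigma_k\le\tau/2$. Moreover $\sum q_k\sigma_k\le C\tau$, $\sum1/q_k\le C$, and
\[
\prod_{k<n}\sigma_k^{-\frac d2(\frac1{q_k}-\frac1{q_{k+1}})}\le C\tau^{-\frac d2(\frac12-\frac1q)}\le C\tau^{-d/4}.
\]
We apply Lemma~\ref{lem:weights}(a) up to time $t-1-\sum\sigma_k$, and then \eqref{eq:step} on consecutive intervals of lengths $\sigma_0,\dots,\sigma_{n-1}$. The result is
\[
\norm{\ee^\psi f(t-1)}_q\le C\tau^{-d/4}\ee^{C\alpha^2\tau}\norm{\ee^\psi h}_2 .
\]
Finally, $f(t)^{q/2}\le P_{t,t-1}(f(t-1)^{q/2})$. We estimate the right-hand side by Lemma~\ref{lem:local}(a) and Lemma~\ref{lem:weights}(a) with the weight $q\psi/2$, and take the power $2/q$:
\[
\ee^{\psi(x)}f(t,x,v)\le C\exp\big(\abs v^2/q+\alpha+Cq\alpha^2\big)\norm{\ee^\psi f(t-1)}_q .
\]
As $\tau\le q\le\kappa\tau$, this proves \eqref{eq:2infty}.
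\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
Use the Chapman--Kolmogorov identity at the midpoint and the Cauchy--Schwarz inequality. Apply Proposition~\ref{prop:L2} with a linear $\psi$ to one factor, and its adjoint version with $-\psi$ to the other. This gives
\[
\Gamma(t,x,v,s,y,w)\le C\tau^{-d/2}\exp\big(-\alpha\abs{x-y}+C\alpha^2\tau+C(\abs v^2+\abs w^2)/\tau\big).
\]
Now choose $\alpha=c\abs{x-y}/\tau$.
\end{proof}

We also record where the mass of the kernel is located.

\begin{coro}\label{cor:mass}
There is a universal $k_0\ge4$ with the following property. Let $\tau\ge\frac12$, $k\ge k_0$ and $m=1+\abs w/\sqrt\tau$. Then the $\mu$-integral of $\Gamma(t,\cdot,s,y,w)$ outside the set
\[
\{(x,v):\abs{x-y}\le km\sqrt\tau,\ \abs v\le km\}
\]
is at most $\ee^{-k/4}$, and in particular at most $\frac12$.
\end{coro}

\begin{proof}
Let $\psi(x)=m\abs{x-y}/\sqrt\tau$. The adjoint version of Proposition~\ref{prop:L2} gives $\norm{\ee^\psi\Gamma}_2\le C\tau^{-d/4}\ee^{Cm^2}$. For $k\ge4$, the integral of $\ee^{-2\psi}$ outside the set is at most
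\[
C\tau^{d/2}\big(\ee^{-km^2}+\ee^{-k^2m^2/4}\big)\le C\tau^{d/2}\ee^{-km^2}.
\]
By the Cauchy--Schwarz inequality, the mass outside is at most $C\ee^{(C-k/2)m^2}$.
\end{proof}

\section{Nash's $G$ bound in the diffusive scaling}\label{sec:G}

The proof needs two preparations. The first is a lower bound for bounded times.

\begin{lemma}\label{lem:unit}
For $1\le\tau\le T$,
\[
\Gamma(t,x,v,s,y,w)\ge\exp\big(-C_T(1+\abs{x-y}^2+\abs v^2+\abs w^2)\big).
\]
\end{lemma}

\begin{proof}
Let $M=1+\abs{x-y}+\abs v+\abs w$. By Corollary~\ref{cor:mass}, half of the mass of $\Gamma(s+\frac12,\cdot,s,y,w)$ lies in $\{\abs{x'-y}+\abs{v'}\le CM\}$. This set has $\mu$-measure at most $CM^d$, so it contains a point at which the kernel is at least $cM^{-d}$. Lemma~\ref{lem:local}(b) connects that point to $(t,x,v)$.
\end{proof}

The second is a weighted solution of the divergence equation. Such equations are a familiar tool in hypocoercivity, see \cite{CLW,DHHM}.

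\begin{lemma}\label{lem:div}
Let $\tau\ge1$, and let $h$ be Lipschitz on $\R^d$ with $\int h\dx x=0$ and $\abs h+\abs{\nabla h}\le\varphi_\tau$. Then there is a vector field $J$ with
\[
\nabla\cdot J=h,\qquad\abs J+\abs{\nabla J}\le C\sqrt\tau\,\varphi_\tau .
\]
\end{lemma}

\begin{proof}
Let $\pi(\xi)=(2\sqrt\tau)^{-1}\ee^{-\abs\xi/\sqrt\tau}$, so that $\varphi_\tau$ is comparable to $\prod_i\pi(x_i)$. Define $h_0=h$ and $h_i=\pi(x_i)\int h_{i-1}\dx x_i$. Then $\abs{h_i}+\abs{\nabla h_i}\le C\varphi_\tau$ and $h_d=0$. The function $h_{i-1}-h_i$ has zero integral in $x_i$, so we can set
\[
J_i=\int_{-\infty}^{x_i}(h_{i-1}-h_i)\dx x_i'=-\int_{x_i}^\infty(h_{i-1}-h_i)\dx x_i' .
\]
The bounds follow from the first formula when $x_i\le0$ and from the second when $x_i\ge0$. The divergence telescopes to $h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
For $\tau\le8$, the claim follows from Lemma~\ref{lem:unit}. Let $\tau>8$, write $\varphi=\varphi_\tau$, and set
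\[
f=\tau^{d/2}\,\Gamma(\cdot,0,y,w),\qquad g=\log(f+\eta),\qquad0<\eta\le1 .
\]
All constants will be independent of $\eta$, and monotone convergence gives the claim as $\eta\to0$. For times in $[1,\tau]$ we have $f\in\W$, and the chain rule gives
\begin{equation}\label{eq:log}
(\partial_t+\T)g+\nabla_v^*(\fra\nabla_vg)=\fra\nabla_vg\cdot\nabla_vg .
\end{equation}
Define
\[
G(t)=\int g(t)\,\varphi\dx\mu,\qquad D(t)=\int\abs{\nabla_vg(t)}^2\varphi\dx\mu .
\]

\emph{Step 1: almost monotonicity and a crude bound.} We test \eqref{eq:log} with $\varphi$, which does not depend on $v$. By \eqref{eq:gibp} and $\abs{\nabla\varphi}\le\sqrt{d/\tau}\,\varphi$,
\begin{equation}\label{eq:Gprime}
G'=\int\fra\nabla_vg\cdot\nabla_vg\,\varphi\dx\mu+\int\nabla_vg\cdot\nabla\varphi\dx\mu\ge\frac\lambda2D-\frac{C_1}\tau .
\end{equation}
Lemma~\ref{lem:unit} and $\abs y,\abs w\le\sqrt\tau$ give
\begin{equation}\label{eq:crude}
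G(1)\ge-C\int\big(1+\abs{x-y}^2+\abs v^2+\abs w^2\big)\varphi\dx\mu\ge-C\tau .
\end{equation}

\emph{Step 2: a weight under which $g$ is not too negative.} Fix $t\in[\tau/2,\tau-1]$, so that $t-1\ge\tau/4$. Define
\[
N(x)=\int_{\{\abs{v'}\le3k_0\}}(1-\abs{x-x'})_+\,f(t-1,x',v')\dx\mu(x',v'),\qquad Z=\int N\varphi\dx\mu .
\]
By \eqref{eq:upper}, $f(t-1)\le C$ on $\{\abs{v'}\le3k_0\}$. Hence $N+\abs{\nabla N}\le C$. By Corollary~\ref{cor:mass}, the integral of $f(t-1)$ over $\{\abs{x'}\le C\sqrt\tau,\ \abs{v'}\le3k_0\}$ is at least $\tau^{d/2}/2$. Since $\varphi\ge c\tau^{-d/2}$ within distance one of this set, $Z\ge c$.

For $t'\in[t,t+1]$, the Chapman--Kolmogorov identity and Lemma~\ref{lem:unit} yield
\[
f(t',x,v)\ge c\,\ee^{-C\abs v^2}N(x).
\]
Using $N\log N\ge-1$, we conclude that
\begin{equation}\label{eq:good}
\frac1Z\int g(t')\,N\varphi\dx\mu\ge\frac1Z\int\big(\log N-C-C\abs v^2\big)N\varphi\dx\mu\ge-C .
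\end{equation}

\emph{Step 3: comparison of the two means.} The function $h=(1-N/Z)\varphi\,\ee^{-U}$ has zero integral, and $\abs h+\abs{\nabla h}\le C\varphi$ by \eqref{H2}. Lemma~\ref{lem:div} provides $J$ with $\nabla\cdot J=h$ and $\abs J+\abs{\nabla J}\le C\sqrt\tau\varphi$. Fix an odd vector field $b\in\mathrm C_c^\infty(\R^d;\R^d)$ with $\int v_ib_j\dx\gamma=\delta_{ij}$. Let $\zeta\ge0$ be a translate of a fixed bump function, supported in $(t,t+1)$, with $\int\zeta=1$. Integrating \eqref{eq:log} against $\zeta\,J\cdot b\dx t'\dx x\dx\gamma$ gives
\begin{multline*}
-\int g\Big(\zeta'\,J\cdot b+\zeta\sum_{i,j}v_ib_j\,\partial_iJ_j\Big)\\
=\int\zeta\Big(\big(\nabla U\cdot\nabla_vg+\fra\nabla_vg\cdot\nabla_vg\big)J\cdot b-\fra\nabla_vg\cdot\nabla_v(J\cdot b)\Big).
\end{multline*}
On the left, we split $g=\bar g+(g-\bar g)$. By the choice of $b$, the contribution of $\bar g$ is $-\iint\zeta\,\bar g\,h\dx x\dx t'$. All other terms together are bounded by
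\[
C\sqrt\tau\int_t^{t+1}\!\!\int\big(\abs{g-\bar g}+\abs{\nabla_vg}+\abs{\nabla_vg}^2\big)\varphi\dx\mu\dx t' .
\]
Put $\D=\int_t^{t+1}D$. By \eqref{eq:gp}, the last expression is at most $C\sqrt\tau(\D^{1/2}+\D)$. On the other hand,
\[
\int\bar g\,h\dx x=G-\frac1Z\int gN\varphi\dx\mu .
\]
Together with \eqref{eq:good}, this proves
\begin{equation}\label{eq:poinG}
\int\zeta G\dx t'\ge-C_2-C\sqrt\tau\big(\D^{1/2}+\D\big).
\end{equation}

\emph{Step 4: conclusion.} Let $A(t)=-G(t)-C_1t/\tau-C_2$. By \eqref{eq:Gprime} and \eqref{eq:crude}, $A$ is nonincreasing and $A\le C\tau$ on $[1,\tau]$. We must show $A(\tau)\le C$, so we may assume $A\ge1$ on $[1,\tau]$.

Let $t\in[\tau/2,\tau-1]$ and $a=A(t+1)$. By monotonicity and \eqref{eq:poinG}, $a\le C\sqrt\tau(\D^{1/2}+\D)$. Therefore
\[
A(t)-a\ge\frac\lambda2\D\ge c\min\Big\{\frac{a^2}\tau,\frac a{\sqrt\tau}\Big\}\ge c\,\frac{a^{3/2}}\tau .
\]
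The last inequality uses $1\le a\le C\tau$; this is where the crude bound enters. Since $a^{1/2}/\tau\le C$, it follows that
\[
A(t)^{-1/2}\le a^{-1/2}\big(1+c\,a^{1/2}/\tau\big)^{-1/2}\le A(t+1)^{-1/2}-c/\tau .
\]
We sum this over $t=\tau-1,\tau-2,\dots$, which gives at least $\tau/4$ admissible values. The result is $A(\tau)^{-1/2}\ge c$.
\end{proof}

\section{The lower bound on the fundamental solution}\label{sec:lower}

As in \cite{FS,DN}, the $G$ bound first gives an estimate near the diagonal.

\begin{lemma}\label{lem:near}
If $\tau\ge2$ and $\abs{x-y},\abs v,\abs w\le\sqrt{\tau/2}$, then $\Gamma(t,x,v,s,y,w)\ge c\tau^{-d/2}$.
\end{lemma}

\begin{proof}
We may assume $y=0$. Let $\sigma=\tau/2$, $\Gamma_1=\Gamma(t,x,v,s+\sigma,\cdot)$ and $\Gamma_2=\Gamma(s+\sigma,\cdot,s,0,w)$. Since $\varphi_\sigma\le C\sigma^{-d/2}$, Jensen's inequality gives
\begin{align*}
\sigma^{d/2}\,\Gamma(t,x,v,s,0,w)&\ge c\int\sigma^d\,\Gamma_1\Gamma_2\,\varphi_\sigma\dx\mu\\
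&\ge c\exp\int\big(\log(\sigma^{d/2}\Gamma_1)+\log(\sigma^{d/2}\Gamma_2)\big)\varphi_\sigma\dx\mu .
\end{align*}
Apply Lemma~\ref{lem:G} to $\Gamma_2$ and its adjoint version to $\Gamma_1$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lower}]
\emph{Step 1: $\abs v,\abs w\le1$ and $\tau\ge4$.} Divide $[s,t]$ into $n$ steps of length $\sigma=\tau/n$, and put $x_j=y+\frac jn(x-y)$.

If $\abs{x-y}\le\tau/8$, take $n=\max\{1,\lceil16\abs{x-y}^2/\tau\rceil\}$. Then $\sigma\ge2$ and $\abs{x_{j+1}-x_j}\le\sqrt\sigma/4$. In the Chapman--Kolmogorov identity, restrict the $j$th intermediate point to $B_{\sqrt\sigma/8}(x_j)\times B_1$. Lemma~\ref{lem:near} applies to every step, so
\[
\Gamma\ge(c\sigma^{-d/2})^n(c\sigma^{d/2})^{n-1}\ge c\tau^{-d/2}\ee^{-C\abs{x-y}^2/\tau}.
\]

If $\abs{x-y}>\tau/8$, take $n=\lfloor\tau\rfloor$ and restrict to $B_1(x_j)\times B_1$. By Lemma~\ref{lem:unit}, each step contributes at least $\exp(-C\abs{x-y}^2/\tau^2)$. The same bound follows.

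\emph{Step 2: arbitrary velocities.} By Lemma~\ref{lem:unit}, we may assume $\tau\ge16$. Corollary~\ref{cor:mass} shows that half of the mass of $\Gamma(s+\tau/4,\cdot,s,y,w)$ lies in
\[
\big\{\abs{y'-y}\le C(\sqrt\tau+\abs w),\ \abs{w'}\le C(1+\abs w/\sqrt\tau)\big\}.
\]
Apply Lemma~\ref{lem:unit} for one more unit of time. At time $s+\tau/4+1$, the kernel then has mass at least $c\,\ee^{-C\abs w^2/\tau}$ in
\[
\big\{\abs{y''-y}\le C(\sqrt\tau+\abs w),\ \abs{w''}\le1\big\}.
\]
The adjoint version gives the corresponding statement for $\Gamma(t,x,v,t-\tau/4-1,\cdot)$. The remaining time is $\tau/2-2\ge\tau/4\ge4$. Positions in the two sets differ by at most $\abs{x-y}+C(\sqrt\tau+\abs v+\abs w)$. Step 1 and the Chapman--Kolmogorov identity now give \eqref{eq:lower}.
\end{proof}

\section{The weak Harnack inequality and H\"older continuity}\label{sec:holder}

We adapt the localisation argument of Fabes and Stroock \cite{FS}. The new point is the treatment of the boundary in velocity, whose influence is exponentially small in $R^2$.

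\begin{proof}[Proof of Theorem~\ref{thm:holder}]
(a) Let $R=Kr$ and $s=-2r^2$. The constant $K$ will be chosen large at the end, and the constants $c,C$ do not depend on it. Put
\[
h=f(s)\one_{B_r\times B_r},\qquad u=P_{\cdot,s}h,\qquad\mathfrak m=r^{-d}\norm h_1,\qquad\mathfrak i=\inf_{\Q_r}f .
\]
By \eqref{eq:lower}, $u\ge c_1\mathfrak m$ on $\Q_r$, with a universal $c_1>0$. We show that $f$ is not much smaller than $u$.

First we need a crude bound. Join a point of $\{s\}\times B_r\times B_r$ to a point $(t,x,v)\in\Q_r$ by between $2$ and $4r^2$ time steps of length in $[\frac12,1]$, with all intermediate points equal to $(x,0)$. Lemma~\ref{lem:local}(b) applies with $M\le Cr$ to the first and last step, and with $M=1$ to the others. Hence $\norm h_\infty\le\ee^{Cr^2}\mathfrak i$. By Lemma~\ref{lem:weights}(b),
\begin{equation}\label{eq:crudeu}
\norm{\ee^{\vartheta_0\abs v^2}u(t)}_2\le\ee^{Cr^2}\mathfrak i\qquad\text{for }s\le t\le0 .
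\end{equation}

Next we bound $u$ on $\{\abs x\ge R/2,\ \abs v\le\delta R\}$. Here $\delta\in(0,1)$ is small and universal, and $K\ge8/\delta$. For $\tau=t-s\ge1$, \eqref{eq:upper} gives
\[
u\le C\tau^{-d/2}\ee^{-cR^2/\tau}\norm h_1\le CK^{-d}\mathfrak m .
\]
For $\tau\le1$, note that $u$, extended by zero to $t<s$, is a solution in $\{\abs x>r\}$. We apply Lemma~\ref{lem:local}(a), and Lemma~\ref{lem:weights}(a) with $\psi=\frac{\lambda R}{16}\operatorname{dist}(\cdot,B_r)$. This gives
\[
u\le C\exp\big(\delta^2R^2/2-\lambda R^2/128\big)\norm h_2\le\ee^{Cr^2-cR^2}\mathfrak i .
\]
So in both cases $u\le\ell:=CK^{-d}\mathfrak m+\ee^{Cr^2-cR^2}\mathfrak i$.

Consider $W=(u-f-\ell)_+$ on $(s,0)\times B_R\times B_{\delta R}$. It is the positive part of a solution. It vanishes for $t=s$ and for $\abs x\ge R/2$, and $W\le u$. Let $\chi=\chi(v)$ be a cutoff supported in $B_{\delta R}$, equal to one on $B_{\delta R/2}$, with $\abs{\nabla\chi}\le1$. Testing with $\chi^2W$ and using \eqref{eq:crudeu}, we find
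\[
\frac12\frac{\mathrm d}{\mathrm dt}\int\chi^2W^2\dx\mu\le\int\big(\Lambda\abs{\nabla\chi}^2+L\abs{\nabla\chi}\big)W^2\dx\mu\le\ee^{Cr^2-cR^2}\mathfrak i^2 .
\]
Integrating in time and applying Lemma~\ref{lem:local}(a) gives $W\le\ee^{Cr^2-cR^2}\mathfrak i$ on $\Q_r$. There we have $f\ge u-\ell-W$, so
\[
\mathfrak i\ge(c_1-CK^{-d})\,\mathfrak m-2\ee^{(C-cK^2)r^2}\mathfrak i .
\]
For a large universal $K$, this yields $2\mathfrak i\ge c_1\mathfrak m/2$.

(b) Apply (a) to $f-\inf_{\Q_{Kr}}f$ and to $\sup_{\Q_{Kr}}f-f$, and add the results. As $\mu(B_r\times B_r)\ge cr^d$, we get $\osc_{\Q_r}f\le(1-c)\osc_{\Q_{Kr}}f$ for $r\ge1$. Iteration gives (b). We may take $\beta$ no larger than the local H\"older exponent in the Euclidean distance.

(c) Return to the variables of \eqref{eq:kfp}, and put $R=1/(2\epsilon)$. If $R<2$, the claim is the local H\"older estimate. Otherwise assume $t\ge t'$, translate $(t,x)$ to the origin, and let $\varrho=\abs{t-t'}^{1/2}+\abs{x-x'}+\abs{v-v'}$. Then $f$ is a solution in $\Q_R$, and we need the bound $C(\varrho/R)^\beta\norm f_\infty$.

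This bound is trivial for $\varrho>R/2$. For $1\le\varrho\le R/2$, it is (b) with $r=2\varrho$. For $\varrho<1$, the local H\"older estimate bounds the difference by $C\varrho^\beta\osc_{\Q_2}f$, and we apply (b) with $r=2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fail}]
Choose $w$ with $\abs w=2Kr$, and set $\sigma=\log(2Kr)$ and $s=-2r^2-\sigma$. Let $f_r=\Gamma(\cdot,s,-w,w)$ for $t>s$, and $f_r=0$ for $t\le s$. The pole lies outside $B_{Kr}\times\R^d$, so $f_r$ is a smooth solution in $\R\times B_{Kr}\times\R^d$. By \eqref{eq:upper}, $\sup_{\Q_r}f_r\le C_Kr^{-d}$ for large $r$.

The measure $f_r(-2r^2)\mu$ is the law at time $\sigma$ of the process
\[
\mathrm dX=V\dx t,\qquad\mathrm dV=-V\dx t+\sqrt2\dx B,\qquad(X_0,V_0)=(-w,w).
\]
Its mean is $(-\ee^{-\sigma}w,\ee^{-\sigma}w)$, and both components of the mean have length one. Each coordinate of $X_\sigma$ has variance at most $2\sigma$, and each coordinate of $V_\sigma$ has variance at most $1$. By Chebyshev's inequality, half of the mass lies in $B_{M\sqrt\sigma}\times B_M$ for a dimensional $M$. For large $r$, this set is contained in $B_r\times B_M$. H\"older's inequality then shows that the quotient in the statement is at least $c_K(r/\sqrt\sigma)^{d(1-1/p)}$, which tends to infinity.
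\end{proof}

\section{Langevin dynamics in a random medium}\label{sec:random}

We now work under the assumptions of Theorem~\ref{thm:llt}. Theorems~\ref{thm:bounds} and~\ref{thm:holder} give compactness of the rescaled kernels in every realisation; local limit theorems are derived in this way for random walks in \cite{BH}. We identify the limit by Tartar's method of oscillating test functions, see \cite{JKO}.

A random field is \emph{stationary} if $F^\omega(x+x',v)=F^{\theta_{x'}\omega}(x,v)$. For such a field we put
\[
\norm F_\E^2=\E\int_{[0,1]^d\times\R^d}\abs F^2\dx x\dx\gamma .
\]

\begin{lemma}\label{lem:corrector}
For $1\le k\le d$, there is a random function $\Phi_k(x,v)$ such that $\nabla_v\Phi_k$ is stationary with $\norm{\nabla_v\Phi_k}_\E\le C$, and almost surely
\[
-\T\Phi_k+\nabla_v^*(\fra\nabla_v\Phi_k)=0,\qquad
\epsilon\Phi_k(x/\epsilon,v)-c_\epsilon\to x_k\quad\text{in }\L^2_\loc(\mathrm dx;\L^2(\gamma))
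\]
as $\epsilon\to0$, for suitable random constants $c_\epsilon$.
\end{lemma}

\begin{proof}
For $\delta\in(0,1]$, let $\psi=-\alpha\abs x$ with $\alpha^2=\lambda\delta/4$. By the adjoint version of Lemma~\ref{lem:weights}(a), the integral
\[
\chi_\delta=\int_0^\infty\ee^{-\delta t}P_{t,0}^*v_k\dx t
\]
converges in $\L^2(\ee^{2\psi}\mu)$. It defines a stationary field which solves
\begin{equation}\label{eq:massive}
\delta\chi_\delta-\T\chi_\delta+\nabla_v^*(\fra\nabla_v\chi_\delta)=v_k=\nabla_v^*e_k .
\end{equation}
We test with $\ee^{2\psi}\chi_\delta$, first with the source truncated in $x$. By \eqref{eq:davies},
\[
\delta\norm{\ee^\psi\chi_\delta}_2^2+\norm{\ee^\psi\nabla_v\chi_\delta}_2^2\le C\norm{\ee^\psi}_2^2 .
\]
Taking expectations gives $\delta\norm{\chi_\delta}_\E^2+\norm{\nabla_v\chi_\delta}_\E^2\le C$.

Let $m_\delta(x)$ be the convolution of $\bar\chi_\delta$ with a fixed mollifier supported in $B_1$, and let $\xi_\delta=\chi_\delta-m_\delta$. The adjoint version of Lemma~\ref{lem:poincare}, with $S=v_k-\delta\chi_\delta$, gives
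\[
\norm{\xi_\delta}_\E+\norm{\nabla_v\xi_\delta}_\E+\norm{\nabla m_\delta}_\E\le C .
\]
Along a sequence $\delta\to0$, these three fields converge weakly to stationary fields $\xi$, $\nabla_v\xi$ and $\mathbf p$. Like $\nabla m_\delta$, the field $\mathbf p$ is curl-free and has mean zero. Thus $\mathbf p=\nabla m$ for some random $m\in\H^1_\loc$. Since $\norm{\delta\chi_\delta}_\E\to0$, we may pass to the limit in \eqref{eq:massive} against countably many test functions. So $\Phi_k=x_k+m+\xi$ solves the asserted equation almost surely.

By the ergodic theorem, $\epsilon\xi(\cdot/\epsilon,\cdot)\to0$ strongly and $\mathbf p(\cdot/\epsilon)\rightharpoonup0$ weakly in $\L^2_\loc$, almost surely. Rellich's theorem then shows that $\epsilon m(\cdot/\epsilon)$, minus its mean over $B_1$, tends to zero in $\L^2_\loc$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:llt}]
Define
\[
\bar A_{kl}=\E\int\ee^{-U}\partial_{v_l}\Phi_k\dx\gamma,\qquad\Sigma=\frac{\bar A+\bar A^T}{2\bar\rho},\qquad\rho_\epsilon=\ee^{-U(\cdot/\epsilon)} .
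\]
Fix $\omega$ for which Lemma~\ref{lem:corrector} holds and the ergodic theorem applies to $\ee^{-U}$, $\int\ee^{-U}\nabla_v\Phi_k\dx\gamma$ and $\int\abs{\nabla_v\Phi_k}^2\dx\gamma$. Take sequences $\epsilon\to0$, $y_\epsilon\to y$ and $\abs{w_\epsilon}\le M$, and set
\[
f_\epsilon(t,x,v)=\epsilon^{-d}\,\Gamma(t/\epsilon^2,x/\epsilon,v,0,y_\epsilon/\epsilon,w_\epsilon).
\]
By \eqref{eq:upper}, for $t\ge\epsilon^2$,
\begin{equation}\label{eq:dom}
f_\epsilon\le C_Mt^{-d/2}\exp\big(-c\abs{x-y_\epsilon}^2/t+C\epsilon^2\abs v^2/t\big).
\end{equation}
In view of this bound, it suffices to show that a subsequence of $f_\epsilon$ converges locally uniformly on $\{t>0\}$ to $\bar\rho^{-1}$ times the heat kernel of $\partial_t-\Sigma:\nabla^2$ with pole at $y$.

\emph{Compactness.} For $t$ away from zero, \eqref{eq:dom} bounds $f_\epsilon$ on $\{\abs v\le C/\epsilon\}$. By Theorem~\ref{thm:holder}(b), on compact subsets of $\{t>0\}$ we therefore have
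\[
\abs{f_\epsilon(t,x,v)-f_\epsilon(t',x',v')}\le C'\big(\abs{t-t'}^{1/2}+\abs{x-x'}+\epsilon\big)^\beta,
\]
with $C'$ independent of $\epsilon$. So a subsequence converges locally uniformly to a continuous function $u(t,x)$. By \eqref{eq:dom}, it also converges in $\L^2_\loc(\mathrm dt\,\mathrm dx;\L^2(\gamma))$. Moreover, $u\le C_Mt^{-d/2}\ee^{-c\abs{x-y}^2/t}$, and conservation of mass gives $\bar\rho\int u\dx x=1$.

By the energy identity, $\epsilon^{-1}\nabla_vf_\epsilon$ is bounded in $\L^2(\mathrm dt\,\mathrm dx\,\mathrm d\gamma)$ on $\{t>t_0\}$, for each $t_0>0$. We may thus assume that
\[
\rho_\epsilon\int\epsilon^{-1}\nabla_vf_\epsilon\dx\gamma\rightharpoonup j\qquad\text{in }\L^2_\loc .
\]

\emph{Identification.} Let $\zeta\in\mathrm C_c^\infty((0,\infty)\times\R^d)$. Let $\Psi_\epsilon$ be either $1$ or $\epsilon\Phi_k(x/\epsilon,v)-c_\epsilon$. In both cases, $\Psi_\epsilon$ solves the adjoint of \eqref{eq:knudsen}. By \eqref{eq:gibp}, the product $\zeta\Psi_\epsilon$ belongs to the rescaled space $\W$. Testing the equation for $f_\epsilon$ with it and using \eqref{eq:gibp} again, we obtain
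\[
\int\Big(f_\epsilon\Psi_\epsilon\,\partial_t\zeta+\epsilon^{-1}\big(\Psi_\epsilon\nabla_vf_\epsilon+f_\epsilon\nabla_v\Psi_\epsilon\big)\cdot\nabla\zeta\Big)\rho_\epsilon\dx\gamma\dx x\dx t=0 .
\]
Every term is a product of strongly convergent factors and one weakly convergent factor. For the two choices of $\Psi_\epsilon$, the limits are
\begin{gather}
\int\big(\bar\rho u\,\partial_t\zeta+j\cdot\nabla\zeta\big)\dx x\dx t=0,\label{eq:cons}\\
\int\Big(\bar\rho u\,x_k\partial_t\zeta+x_k\,j\cdot\nabla\zeta+u\sum_l\bar A_{kl}\partial_l\zeta\Big)\dx x\dx t=0 .\label{eq:flux}
\end{gather}
Subtracting \eqref{eq:cons}, tested with $x_k\zeta$, from \eqref{eq:flux} gives $j=-\bar A\nabla u$ in the sense of distributions. Hence $\partial_tu=\Sigma:\nabla^2u$.

The Gaussian bound and the mass show that $u(t)\to\bar\rho^{-1}\delta_y$ as $t\to0$. So the Fourier transform of $u(t)$ is $\bar\rho^{-1}\exp(-\mathrm iy\cdot\xi-t\,\Sigma\xi\cdot\xi)$. Since $u(t)\in\L^1$, the Riemann--Lebesgue lemma forces $\Sigma$ to be positive definite. This identifies $u$.
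\end{proof}

\begin{coro}\label{cor:ip}
Assume in addition that $\fra=\id$ and that $\nabla U$ is Lipschitz. Let
\[
\mathrm dX=V\dx t,\qquad\mathrm dV=-\nabla U(X)\dx t-V\dx t+\sqrt2\dx B .
\]
For almost every medium and every initial point, $(\epsilon X_{t/\epsilon^2})_{t\ge0}$ converges in law in $\mathrm C([0,\infty);\R^d)$ to a Brownian motion with covariance $2\Sigma$.
\end{coro}

\begin{proof}
The transition density of $(X,V)$ with respect to $\mu$ is $\Gamma$. The Markov property, Theorem~\ref{thm:llt} and $\rho_\epsilon\rightharpoonup\bar\rho$ give vague convergence of the finite-dimensional distributions. The limits are probability measures, so the convergence is weak.

For tightness, let $\mathbf E$ denote expectation over $B$ in a fixed medium. Corollary~\ref{cor:mass} gives $\sup_{s\ge1}\mathbf E\abs{V_s}^4<\infty$. It also gives
\[
\mathbf E\abs{X_t-X_s}^4\le C\big(\abs{t-s}^2+\mathbf E\abs{V_s}^4\big)\qquad\text{for }t-s\ge1 .
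\]
For $t-s\le1$ we use $X_t-X_s=\int_s^tV$. Thus $\mathbf E\abs{X_t-X_s}^4\le C'\abs{t-s}^2$ for all $s,t\ge1$, where $C'$ depends on the initial velocity. Kolmogorov's criterion applies, and the initial interval $[0,1]$ is negligible after rescaling.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAMN} D.~Albritton, S.~Armstrong, J.-C.~Mourrat and M.~Novack. Variational methods for the kinetic Fokker--Planck equation. \emph{Anal. PDE} 17 (2024), 1953--2010.

\bibitem{AZ} F.~Anceschi and Y.~Zhu. On a spatially inhomogeneous nonlinear Fokker--Planck equation: Cauchy problem and diffusion asymptotics. \emph{Anal. PDE} 17 (2024), 379--420.

\bibitem{Aronson} D.~G.~Aronson. Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.} 73 (1967), 890--896.

\bibitem{Auscher} P.~Auscher. Fundamental solutions to Kolmogorov--Fokker--Planck equations with unbounded lower order terms. arXiv:2611.02886.

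\bibitem{AIN1} P.~Auscher, C.~Imbert and L.~Niebel. Weak solutions to Kolmogorov--Fokker--Planck equations: regularity, existence and uniqueness. arXiv:2403.17464.

\bibitem{AIN2} P.~Auscher, C.~Imbert and L.~Niebel. Fundamental solutions to Kolmogorov--Fokker--Planck equations with rough coefficients: existence, uniqueness, upper estimates. arXiv:2403.17468.

\bibitem{BH} M.~T.~Barlow and B.~M.~Hambly. Parabolic Harnack inequality and local limit theorem for percolation clusters. \emph{Electron. J. Probab.} 14 (2009), 1--26.

\bibitem{Benabou} G.~Benabou. Homogenization of Ornstein--Uhlenbeck process in random environment. \emph{Comm. Math. Phys.} 266 (2006), 699--714.

\bibitem{BDMMS} E.~Bouin, J.~Dolbeault, S.~Mischler, C.~Mouhot and C.~Schmeiser. Hypocoercivity without confinement. \emph{Pure Appl. Anal.} 2 (2020), 203--232.

\bibitem{CLW} Y.~Cao, J.~Lu and L.~Wang. On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics. \emph{Arch. Ration. Mech. Anal.} 247 (2023), no.~90.

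\bibitem{Davies} E.~B.~Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109 (1987), 319--333.

\bibitem{DHHM} H.~Dietert, F.~H\'erau, H.~Hutridurga and C.~Mouhot. Quantitative geometric control in linear kinetic theory. arXiv:2209.09340.

\bibitem{DMNZ} H.~Dietert, C.~Mouhot, L.~Niebel and R.~Zacher. Critical trajectories in kinetic geometry. arXiv:2508.14868.

\bibitem{DN} H.~Dietert and L.~Niebel. Nash's $G$ bound for the Kolmogorov equation. arXiv preprint, October 2025.

\bibitem{FS} E.~B.~Fabes and D.~W.~Stroock. A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash. \emph{Arch. Rational Mech. Anal.} 96 (1986), 327--338.

\bibitem{Gaddy1} P.~Gaddy. Nash--Aronson estimate for the linear kinetic Fokker--Planck equation. Preprint.

\bibitem{Gaddy2} P.~Gaddy. Large-scale regularity for the periodic kinetic Fokker--Planck equation. arXiv:2604.22956.

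\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot and A.~F.~Vasseur. Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 19 (2019), 253--295.

\bibitem{GM} J.~Guerand and C.~Mouhot. Quantitative De Giorgi methods in kinetic theory. \emph{J. \'Ec. polytech. Math.} 9 (2022), 1159--1181.

\bibitem{HP} M.~Hairer and G.~A.~Pavliotis. Periodic homogenization for hypoelliptic diffusions. \emph{J. Stat. Phys.} 117 (2004), 261--279.

\bibitem{IM} C.~Imbert and C.~Mouhot. The Schauder estimate in kinetic theory with application to a toy nonlinear model. \emph{Ann. H. Lebesgue} 4 (2021), 369--405.

\bibitem{JKO} V.~V.~Jikov, S.~M.~Kozlov and O.~A.~Oleinik. \emph{Homogenization of differential operators and integral functionals}. Springer, 1994.

\bibitem{KW} M.~Kassmann and M.~Weidner. The Harnack inequality fails for nonlocal kinetic equations. \emph{Adv. Math.} 459 (2024), 110030.

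\bibitem{LPP} A.~Lanconelli, A.~Pascucci and S.~Polidoro. Gaussian lower bounds for non-homogeneous Kolmogorov equations with measurable coefficients. \emph{J. Evol. Equ.} 20 (2020), 1399--1417.

\bibitem{Lions} J.-L.~Lions. \emph{\'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites}. Springer, 1961.

\bibitem{Moser} J.~Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.} 17 (1964), 101--134.

\bibitem{Nash} J.~Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80 (1958), 931--954.

\bibitem{Necas} J.~Ne\v cas. Sur les normes \'equivalentes dans $W_p^{(k)}(\Omega)$ et sur la coercivit\'e des formes formellement positives. In \emph{\'Equations aux d\'eriv\'ees partielles}, Presses de l'Universit\'e de Montr\'eal, 1966, 102--128.

\bibitem{PV} G.~Papanicolaou and S.~R.~S.~Varadhan. Ornstein--Uhlenbeck process in a random potential. \emph{Comm. Pure Appl. Math.} 38 (1985), 819--834.

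\bibitem{WZ} W.~Wang and L.~Zhang. The $C^\alpha$ regularity of a class of non-homogeneous ultraparabolic equations. \emph{Sci. China Ser. A} 52 (2009), 1589--1606.

\end{thebibliography}

\end{document}
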